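# Plurality is Least Stable for Many Candidates, and the Optimal Hardness of Max-$k$-Cut

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove the Standard Simplex Conjecture for every sufficiently large number of parts $k$ and every correlation $\rho\in[-\frac1{k-1},0)$. Among all partitions of Gaussian space into $k$ parts, in any dimension, the regular simplex partition is the unique minimizer of noise stability. Through known reductions, this settles two problems for all large $k$.

**(I) Plurality is Stablest at negative correlations.** The negative half of the conjecture of Khot, Kindler, Mossel and O'Donnell holds on its entire range. The positive half was recently shown to fail for large $k$.

**(II) Approximability of Max-$k$-Cut.** Under the Unique Games Conjecture, the approximation ratio of the Frieze–Jerrum algorithm is exactly optimal. This was previously known for $k=2$ and $k=3$.

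The main tool is a lower bound on Gaussian orthant probabilities with a remainder term that measures the distance from independence.

## 1 Introduction

### 1.1 Noise Stability of Gaussian Partitions

A (fractional) *partition* of $\mathbb R^n$ into $k$ parts is a measurable map $f=(f_1,\dots,f_k)$ with $f_i\ge0$ and $\sum_if_i=1$. For $\rho$-correlated standard Gaussian vectors $X,Y$, its noise stability is
$$\mathrm{Stab}_\rho(f)=\mathbb E\sum_i f_i(X)f_i(Y).$$
For $k=2$, Borell [Bor85] showed that halfspaces are extremal. For larger $k$ and positive $\rho$, De, Mossel and Neeman [DMN17] and Ghazi, Kamath and Raghavendra [GKR18] showed that the optimum can be approximated in an explicitly bounded dimension. These results make the optimal value computable, but they do not identify it.

A *simplex partition* assigns $x$ to the index maximizing $\langle p_i,x\rangle$, where $p_1,\dots,p_k$ are the vertices of a regular simplex centered at the origin. Write $\Gamma_k(\rho)$ for its noise stability. The Standard Simplex Conjecture of Isaksson and Mossel [IM12] has two halves.

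The first half says that for $\rho>0$ the simplex is the most stable partition into parts of equal measure. Lu [Lu26] recently disproved this for each fixed $\rho\in(0,1)$ and all large $k$. The second half concerns $\rho<0$ and has no constraint on the measures. It is the half that determines the approximability of Max-$k$-Cut.

**Question.** For $-\frac1{k-1}\le\rho<0$, is the simplex the least stable partition into $k$ parts?

We show that it is, for all but finitely many $k$.

**Theorem 1.1 (The Simplex is Least Stable).** *There is an absolute constant $k_0$ such that for all $k\ge k_0$, all $\rho\in[-\frac1{k-1},0)$, all $n$, and every partition $f$ of $\mathbb R^n$ into $k$ parts,*
$$\mathrm{Stab}_\rho(f)\ \ge\ \Gamma_k(\rho).$$
*Equality holds only if $f$ is almost everywhere equal to a simplex partition.*

**Remarks.**

(i) The inequality has no error term, and $k_0$ does not depend on $\rho$ or $n$.

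(ii) The constant $k_0$ is effective but very large, and we do not compute it. The cases $4\le k<k_0$ are not settled here.

(iii) We make no claim for $\rho<-\frac1{k-1}$. These correlations do not occur in the discrete problems below.

### 1.2 Plurality & Max-$k$-Cut

Let $x\in[k]^n$ be uniform. Form $y$ by keeping each $x_i$ independently with probability $(1+(k-1)\rho)/k$, and otherwise replacing it with a uniformly random different symbol. This is possible exactly when $-\frac1{k-1}\le\rho\le1$.

For a map $F$ from $[k]^n$ to probability vectors on $[k]$, put $\mathrm{Stab}_\rho(F)=\mathbb E\langle F(x),F(y)\rangle$. The stability of the plurality rule tends to $\Gamma_k(\rho)$ as $n\to\infty$. The Plurality is Stablest Conjecture [KKMO07, IM12] says that this value is extremal among rules with small low-degree influences.

**Theorem 1.2 (Plurality is Least Stable).** *Let $k\ge k_0$, $\rho\in[-\frac1{k-1},0)$ and $\varepsilon>0$. There are $d$ and $\eta>0$ such that every $F$ with $\mathrm{Inf}_i^{\le d}(F_j)\le\eta$ for all $i,j$ satisfies $\mathrm{Stab}_\rho(F)\ge\Gamma_k(\rho)-\varepsilon$.*

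Max-$k$-Cut asks for a $k$-coloring of a weighted graph that maximizes the weight of the bichromatic edges. The algorithm of Frieze and Jerrum [FJ97] achieves every ratio below
$$\alpha_k=\inf_{-\frac1{k-1}\le\rho<1}\ \frac{1-\Gamma_k(\rho)}{(1-\frac1k)(1-\rho)} .$$

**Theorem 1.3 (Optimal Hardness of Max-$k$-Cut).** *Assume the Unique Games Conjecture. For every $k\ge k_0$ and $\varepsilon>0$, it is NP-hard to approximate Max-$k$-Cut within $\alpha_k+\varepsilon$.*

### 1.3 A Stable Inequality for Gaussian Maxima

Let $N$ be a centered Gaussian vector in $\mathbb R^k$ with unit variances and covariance $R\succeq\frac1k\mathbf 1\mathbf 1^{\mathsf T}$. Mulgund [Mul26a] proved that $\Pr[\max_iN_i\le t]\ge\Phi(t)^k$, where $\Phi$ is the normal distribution function. We need to know how much slack there is when $R\ne I$. Let $s$ be the expected maximum of $k$ independent standard Gaussians.

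**Theorem 1.4.** *For large $k$, $R$ as above, and $t\in[s,s+1/s]$,*
$$\ln\Pr[\max_iN_i\le t]\ \ge\ k\ln\Phi(t)+\tfrac14k^{-2.8}\,\|R^{1/2}-I\|_F^2 .$$

What matters for Theorem 1.1 is that the exponent $2.8$ is less than $3$. We prove a version with unequal thresholds in Section 3.

### 1.4 Related Work

**Hardness of approximation.** The case $k=2$ of Theorems 1.2 and 1.3 is due to [KKMO07, MOO10]. Those works also give hardness for Max-$k$-Cut at $1-\frac1k+(2+o(1))\frac{\ln k}{k^2}$. This agrees with $\alpha_k$ to that order, but does not give the threshold for any particular $k\ge3$.

**Isoperimetry.** Milman and Neeman [MN22] proved that simplex partitions minimize Gaussian perimeter, which corresponds to $\rho\to1$. For parts of unequal measure, shifted simplices are not optimal for noise stability [HMN16]. The first-order term at $\rho=0$ was studied by Khot and Naor [KN09]. Heilman [Hei14] used perturbation from that term to treat three parts at small correlation.

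### 1.5 Comparison with Recent Works of Heilman, Lu and Mulgund

Heilman [Hei26a] proved the conjecture for $k=3$ and $\rho\in[-\frac12,\frac25]$, and deduced the optimal hardness of Max-3-Cut. His rearrangement argument is special to three parts. The case of four or more parts is recorded as open in [Hei26b].

Lu [Lu26] showed that for large $k$ the simplex first loses optimality at a positive correlation asymptotic to $\ln2/\ln\ln k$. Optimality at positive correlations does not imply Theorem 1.1, because changing the sign of $\rho$ reverses the relative sign of the first two nonconstant Hermite levels.

From Mulgund's proof of the Weak Simplex Conjecture [Mul26a] (see also [Mul26b]) we borrow two ideas. One is to add a common Gaussian to all scores. The other is to tilt half-lines exponentially so that a correlation inequality for centered functions applies. That inequality comes from [NT25, MNT26], and the doubling proof we give follows [Mul26a]. What we add is the remainder term, an exact linearization of the second Hermite level, and the control of the higher levels.

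### 1.6 Outline of Proofs

Write $\rho=-r$, so that $\mathrm{Stab}_\rho=W_0-rW_1+r^2W_2-\cdots$, where $W_d$ is the Hermite weight at level $d$. We take a minimizer $f$ and compare it with the simplex partition $f^*$ whose first moments are closest to those of $f$.

**Levels three and above.** By the symmetry of $f^*$, the change in each $W_d$ is quadratic in the distance from $f$ to $f^*$. Relative to level one, these levels have size about $r^2\lesssim k^{-2}$.

**Levels zero, one and two.** We bound these together by the expectation of a function of the maximum of $k$ correlated Gaussians. The bound is an equality at $f^*$. The remainder term then gives a quadratic gain of relative size about $k^{-1.8}$.

The gain exceeds the contribution of the higher levels unless $f=f^*$.

### 1.7 Organization of the Paper

Section 2 fixes notation. Section 3 proves the inequality for maxima, with two lemmas deferred to Appendix A. Section 4 states the bounds on the higher levels, which are proved in Appendix B. Section 5 treats level two. Theorem 1.1 is proved in Section 6, and Theorems 1.2 and 1.3 in Section 7.

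## 2 Preliminaries

Throughout, $k$ is sufficiently large and $0<r\le\frac1{k-1}$. The positive constants $c,C$ and all asymptotic notation are uniform in $n$, $r$ and $f$. Inequalities between vectors are coordinatewise.

### 2.1 Hermite Analysis

Let $\Pi_d$ be the projection onto Hermite level $d$, and let $U_\rho=\sum_d\rho^d\Pi_d$. For a partition put $W_d(f)=\sum_i\|\Pi_df_i\|_2^2$, so that $\mathrm{Stab}_\rho(f)=\sum_d\rho^dW_d(f)$.

Fix $\epsilon_0=10^{-3}$, $\tau=\sqrt{\epsilon_0}$ and $p=1+\tau^{-2}$. We use hypercontractivity [O'D14] in the forms
$$\|U_\tau g\|_p\le\|g\|_2,\qquad \|U_\tau g\|_2\le\|g\|_{p/(p-1)} .$$
We also use the level-one inequality: if $0\le g\le1$ has mean $\mu$, then $|\mathbb E[g(x)x]|\le\mu\sqrt{2\ln(1/\mu)}$.

### 2.2 Gaussian Maxima

Let $\varphi$ be the normal density and $\bar\Phi=1-\Phi$. Recall that $t\bar\Phi(t)\le\varphi(t)\le(1+t)\bar\Phi(t)$ for $t\ge0$. Let $M$ be the maximum of $k$ independent standard Gaussians, and put
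$$s=\mathbb EM,\qquad \zeta=\frac s{k-1}.$$
It is classical that $s\sim\sqrt{2\ln k}$, $\bar\Phi(s)\asymp1/k$, $\varphi(s)\asymp s/k$ and $\operatorname{Var}M\le1$. For each fixed $\eta\in(0,1)$,
$$\Phi\big((1-\eta)s+1\big)^{k-1}\le\exp(-k^{\eta}).\tag{1}$$

Let $\psi=\varphi/\Phi$. Then $\psi'(t)=-\psi(t)(t+\psi(t))\in(-1,0)$. Both $\psi(t)$ and $t+\psi(t)$ are bijections from $\mathbb R$ to $(0,\infty)$. Define $\ell:(0,\infty)\to\mathbb R$ by
$$\ell(t+\psi(t))=\ln\Phi(t)+\tfrac12\psi(t)^2 .\tag{2}$$
At $y=t+\psi(t)$ we have $\ell'(y)=\psi(t)$ and $\ell''(y)=\psi'(t)/(1+\psi'(t))$.

### 2.3 Minimizers and the Nearest Simplex

By adding unused coordinates, we may assume $n\ge k-1$. For a partition $f$, write $\mu_i=\mathbb Ef_i$ and $z_i=\mathbb E[f_i(x)x]$. Note that $\sum_iz_i=0$.

**Lemma 2.1.** *A minimizer of $\mathrm{Stab}_{-r}$ among partitions of $\mathbb R^n$ exists. Every minimizer $f$ satisfies the following.*

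*(a) Almost everywhere, $f_j(x)>0$ implies $U_{-r}f_j(x)=\min_iU_{-r}f_i(x)$.*

*(b) For all $i$, $\mu_i\le1.1/k$ and $|z_i|\le1.5\,\zeta$.*

*Proof.* Partitions form a weakly compact subset of $L^2$, and $U_{-r}$ is compact, so a minimizer exists. Differentiating along the segment from $f$ to any other partition gives (a).

Let $\mu_i$ be the largest measure and $\mu_j$ the smallest. For every $l$, hypercontractivity gives
$$\|U_{-r}f_l-\mu_l\|_p\le\|U_{-r/\tau}f_l-\mu_l\|_2\le r\tau^{-2}\|U_\tau f_l\|_2\le Cr\mu_i^{1-1/p}.$$
By (a), $U_{-r}f_i\le U_{-r}f_j$ on a set of measure at least $\mu_i\ge1/k$. Hence $(\mu_i-\mu_j)\mu_i^{1/p}\le Cr\mu_i^{1-1/p}$, and so $\mu_i-\mu_j=o(\mu_i)$. This bounds $\mu_i$, and the level-one inequality then bounds every $|z_l|$. ∎

We use a standard consequence of the polar decomposition. Let $v_1,\dots,v_k$ have Gram matrix $G$, in a space of dimension at least $k$. The minimum of $\sum_i|v_i-b_i|^2$ over orthonormal $b_1,\dots,b_k$ is
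$$\operatorname{dist}^2(G):=\|G^{1/2}-I\|_F^2\le\|G-I\|_F^2 .$$
It is attained by a frame with $v_i=\sum_j(G^{1/2})_{ij}b_j$.

Fix a minimizer $f$. Add a unit direction $\omega\perp\mathbb R^n$, on which $f$ does not depend, and put
$$v_i=z_i/\zeta+\omega/\sqrt k .$$
Choose $b_1,\dots,b_k\in\mathbb R^{n+1}$ as above. Here $G\mathbf 1=\mathbf 1$, so $\sum_ib_i=\sum_iv_i=\sqrt k\,\omega$. Write $x_i=\langle b_i,x\rangle$ and $x_{\max}=\max_ix_i$.

Let $f^*$ assign $x$ to the index maximizing $x_i$. It is a simplex partition of $\mathbb R^n$, with first moments $z_i^*=\zeta(b_i-\omega/\sqrt k)$. Thus $v_i-b_i=(z_i-z_i^*)/\zeta$. Define
$$\delta=f-f^*,\qquad \Delta_d=W_d(f)-W_d(f^*),\qquad D=\sum_i|v_i-b_i|^2,$$
$$\mathcal L(x)=x_{\max}-\sum_jf_j(x)x_j\ge0,\qquad m=\mathbb E\mathcal L .$$
Then $m=0$ if and only if $f=f^*$ almost everywhere. Expanding the definitions gives
$$\Delta_0=\sum_i(\mu_i-\tfrac1k)^2,\qquad \sum_i\langle v_i-b_i,b_i\rangle=-\frac m\zeta,\qquad \Delta_1=\zeta^2D-2\zeta m .\tag{3}$$

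Finally, let $M_j=\max_{l\ne j}x_l$ and $m_j=\mathbb E\big[|\delta_j|\,|x_j-M_j|\big]$. Separating the maximizing index from the others shows that $\sum_jm_j\le2m$.

## 3 A Stable Inequality for Gaussian Maxima

**Theorem 3.1.** *Let $N\sim\mathcal N(0,R)$ have unit variances, with $R\succeq\theta\theta^{\mathsf T}$ for some $\theta\in\mathbb R^k$. Let $u\in\mathbb R^k$ and $\lambda\in\mathbb R$ satisfy $y_i:=u_i+\lambda\theta_i>0$ for all $i$. Then*
$$\ln\Pr[N\le u]\ \ge\ \sum_i\ell(y_i)-\frac{\lambda^2}2 .$$
*If $|y_i-s|\le5/s$ for all $i$, then $\frac14k^{-2.8}\operatorname{dist}^2(R)$ may be added to the right side.*

Theorem 1.4 is the case $u=t\mathbf 1$, $\theta=\mathbf 1/\sqrt k$, $\lambda=\sqrt k\,\psi(t)$.

For nonsingular $R$ of any size and a vector $a>0$, define
$$L_R(t)=\ln\Pr[N\le t],\qquad \Lambda_R(a)=\sup_t\big(L_R(t)-a\cdot t\big)-\tfrac12a^{\mathsf T}Ra .$$
Write $\Lambda_1$ for the one-dimensional case, and $R_B$ for the principal submatrix on a set $B$. The next two lemmas are proved in Appendix A.

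**Lemma 3.2 (Superadditivity).** *For every partition of the coordinates into blocks $B$, we have $\Lambda_R(a)\ge\sum_B\Lambda_{R_B}(a_B)$.*

Call a block $B$ *admissible* if $|B|=2$, or if $|B|\le k^{1/5}$ and $|R_{ij}|\le k^{-1/4}$ for all distinct $i,j\in B$. For such a block put
$$\gamma_B=k^{-2}\sum_{i<j\in B}\min(R_{ij}^2,k^{-1/2})\ \le\ k^{-2}.$$

**Lemma 3.3 (Gain in a Block).** *If $B$ is admissible and $|t_i-s|\le7/s$ for all $i\in B$, then*
$$L_{R_B}(t_B)\ \ge\ \sum_{i\in B}\ln\Phi(t_i)+\sum_{i<j\in B}R_{ij}\psi(t_i)\psi(t_j)+\gamma_B .$$

*Proof of Theorem 3.1.* We may assume that $R$ is nonsingular. Otherwise replace $(R,\theta)$ by $((1-\eta)R+\eta I,\sqrt{1-\eta}\,\theta)$, adjust $u$ to keep $y$ fixed, and let $\eta\to0$.

The function $L_R$ is concave by Prékopa's theorem. For $a=\nabla L_R(u)>0$, the supremum defining $\Lambda_R(a)$ is therefore attained at $u$. Since $\frac12a^{\mathsf T}Ra\ge\frac12(\theta\cdot a)^2\ge\lambda\,\theta\cdot a-\frac12\lambda^2$, Lemma 3.2 gives
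$$L_R(u)\ \ge\ \sum_B\big(a_B\cdot y_B+\Lambda_{R_B}(a_B)\big)-\frac{\lambda^2}2\tag{4}$$
for every partition into blocks.

Write $a_i=\psi(t_i)$. Then $a_iy_i+\Lambda_1(a_i)=J_i(t_i)$, where
$$J_i(t)=\ln\Phi(t)+\psi(t)(y_i-t)-\tfrac12\psi(t)^2,\qquad J_i'(t)=\psi'(t)\big(y_i-t-\psi(t)\big).$$
So $J_i$ first decreases and then increases, and its minimum value is $\ell(y_i)$. Taking singleton blocks in (4) proves the first assertion.

Now suppose $|y_i-s|\le5/s$ for all $i$. We claim that every admissible block satisfies
$$a_B\cdot y_B+\Lambda_{R_B}(a_B)\ \ge\ \sum_{i\in B}\ell(y_i)+\gamma_B .\tag{5}$$
If $|t_i-s|\le7/s$ for all $i\in B$, evaluate the supremum at $t_B$ and apply Lemma 3.3. The left side of (5) is then at least $\sum_{i\in B}J_i(t_i)+\gamma_B$.

Otherwise $|t_j-s|>7/s$ for some $j\in B$. On the two intervals $6/s\le|t-s|\le7/s$, the function $J_j$ increases away from $s$ at rate at least $cs/k$. Hence $J_j(t_j)\ge\ell(y_j)+c/k\ge\ell(y_j)+\gamma_B$. Applying Lemma 3.2 inside $B$ gives (5) in this case too.

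It remains to choose the blocks. Take a maximal matching $\mathcal M$ of pairs with $|R_{ij}|>k^{-1/4}$, and make each pair a block. Let $\mathcal U$ be the set of unmatched indices. Split $[k]$ at random into groups of size $\lfloor k^{1/5}\rfloor$, with one smaller group if necessary, and intersect the groups with $\mathcal U$.

All these blocks are admissible, and two indices of $\mathcal U$ share a block with probability $(1+o(1))k^{-4/5}$. So some outcome has
$$\sum_B\gamma_B\ \ge\ k^{-2.5}|\mathcal M|+\tfrac12k^{-2.8}\sum_{i<j\in\mathcal U}R_{ij}^2 .$$
Realize $R$ as the Gram matrix of unit vectors. Approximate those indexed by $\mathcal U$ by their best orthonormal frame, and complete the frame arbitrarily. This shows that $\operatorname{dist}^2(R)\le2\sum_{i<j\in\mathcal U}R_{ij}^2+8|\mathcal M|$, which finishes the proof. ∎

We will use the theorem in integrated form. For $0<\kappa\le s/k$, put
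$$h(y)=y-\kappa y^2,\qquad T_1=0.9s,\qquad T_2=\frac1{2\kappa}.$$
Let $\tilde h$ agree with $h$ on $[T_1,T_2]$ and be constant on $(-\infty,T_1]$ and on $[T_2,\infty)$. It is nondecreasing, and $0\le\tilde h'\le1$.

**Proposition 3.4.** *Let $\sigma_i\in[\frac14,2]$ and $\theta_i=1/(\sigma_i\sqrt k)$. Let $N\sim\mathcal N(0,R)$ have unit variances, with $R\succeq\theta\theta^{\mathsf T}$. Put $Y_i=s+\sigma_i(N_i-s)$. Then*
$$\mathbb E\tilde h(\max_iY_i)-\mathbb E\tilde h(M)\le\frac{Cs^2}{k^2}\Big|\sum_i(\sigma_i-1)\Big|+\frac C{ks}\sum_i(\sigma_i-1)^2-\frac{c}{sk^{2.8}}\operatorname{dist}^2(R).$$

*Proof.* Let $P(t)=\Pr[\max_iY_i\le t]$. By convexity of the exponential, the left side is
$$\int\tilde h'(t)\big(\Phi(t)^k-P(t)\big)\,dt\ \le\ \int\tilde h'(t)\,\Phi(t)^k\big(k\ln\Phi(t)-\ln P(t)\big)\,dt .$$
For $t\ge T_1$, apply Theorem 3.1 with $u_i=s+(t-s)/\sigma_i$ and $\lambda=\sqrt k\,\psi(t)$. With $\chi(t)=t-s+\psi(t)$, we have $y_i=s+\chi(t)/\sigma_i\ge0.6s$.

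For $t\in[s,s+1/s]$ the remainder term applies, and $\tilde h'(t)\Phi(t)^k\ge c$. By (2), the integral is therefore at most
$$\sum_iF(1/\sigma_i)-\frac{c}{sk^{2.8}}\operatorname{dist}^2(R),\qquad\text{where }F(x)=\int\tilde h'\,\Phi^k\,\big[\ell(s+\chi)-\ell(s+x\chi)\big]\,dt .$$
Clearly $F(1)=0$. Also $|\sum_i(1/\sigma_i-1)|\le|\sum_i(\sigma_i-1)|+4\sum_i(\sigma_i-1)^2$. So it suffices to show that $|F'(1)|\le Cs^2/k^2$, and that $F''\le C/(ks)$ on $[\frac12,4]$.

*First derivative.* Since $M$ has density $k\Phi^k\psi$,
$$F'(1)=-\tfrac1k\,\mathbb E\big[\tilde h'(M)\,(M-s+\psi(M))\big].$$
We have $\mathbb E(M-s)=0$ and $|\tilde h'(y)-1|\le2\kappa|y|+\mathbf 1_{y<T_1}$. By (1) and Cauchy–Schwarz, $\mathbb E[\tilde h'(M)(M-s)]=O(s^2/k)$. Since $\psi(t)\le2(1+|t|)\bar\Phi(t)$ and $\mathbb E\bar\Phi(M)^2\le2/k^2$, we also have $\mathbb E\psi(M)=O(s/k)$.

*Second derivative.* For $y\ge0.6s$, the solution $t'$ of $t'+\psi(t')=y$ satisfies $y\psi(t')=o(1)$. Hence $-\ell''(y)\le Cy\varphi(y)$.

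Substitute $v=s(t-s)$. For $t\ge T_1$ we have $0<\psi(t)\le1/s$. At $y=s+x\chi$ it follows that
$$|\chi|\le\frac{1+|v|}s,\qquad y\le Cs(1+|v|),\qquad \varphi(y)\le\varphi(s)e^{-xv}.$$
For $T_1\le t\le s$, the bound $\varphi/\bar\Phi\ge0.9s$ gives $\Phi(t)^k\le\exp(-ce^{0.9|v|})$. Therefore
$$F''(x)\le\frac C{ks}\Big[\int_0^\infty(1+v)^3e^{-v/2}\,dv+\int_0^\infty(1+v)^3e^{4v}\exp(-ce^{0.9v})\,dv\Big]\le\frac C{ks}.\qquad∎$$

## 4 Reduction from All Hermite Levels to Low Levels

We return to the setting of Section 2.3. Both lemmas in this section are proved in Appendix B.

The first says that when $m_j$ is small, $\delta_j$ behaves like a thin layer along the boundary of the $j$-th cell. We use orthonormal coordinates that include $x_1,\dots,x_k$.

**Lemma 4.1 (Thin Layers).** *Let $g\in L^2$ and $T\ge0$, and let $Z\ge0$ be a function that does not depend on $x_j$. Then*
$$\mathbb E\Big[|\delta_j|\,|U_\tau g|\,e^{\epsilon_0x_j^2}\,\mathbf 1_{|x_j|\ge T}\,Z\Big]\le Ce^{-(1/4-3\epsilon_0)T^2}\,\|Z\|_4\,\|g\|_2\sqrt{m_j}.\tag{6}$$
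*Moreover, $\|U_\tau\delta_j\|_2^2\le k^{-0.98}m_j$.*

Put $H(x)=\max(1,|x_1|,\dots,|x_k|)$ and $\Omega=\{H>r^{-1/100}\}$.

**Lemma 4.2 (Higher Levels).** *The minimizer $f$ satisfies*

*(a) $\mathbb E[\mathbf 1_\Omega H^2\mathcal L]\le r^{10}m$;*

*(b) $|\Delta_2|\le r^{-0.1}\zeta m$ and $\big|\sum_{d\ge3}(-r)^d\Delta_d\big|\le r^{2.9}\zeta m$.*

## 5 Reduction from Level Two to One-Dimensional Scores

The bound on $\Delta_2$ in Lemma 4.2 is too weak to let us discard level two. We instead test each cell along its own first moment. Put
$$n_i=|z_i/\zeta|^2,\qquad q_i(x)=\langle z_i/\zeta,x\rangle^2-n_i,\qquad Q_i=\mathbb E[f_iq_i].$$
For $f^*$ the corresponding values are $n^*=1-1/k$ and $Q^*=(\mathbb EM^2-1)/k$.

**Lemma 5.1.** *There is a number $A\sim s^2/(2k)$, depending only on $k$, such that*
$$\sum_i(Q_i-Q^*)\ \le\ \frac{\Delta_2}{2A}+A\Big(2\Big|\sum_i(n_i-n^*)\Big|+\sum_i(n_i-n^*)^2\Big).$$

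*Proof.* Let $\bar q=\frac1k\sum_iq_i$. Since $\sum_if_i=1$, we have $\sum_i\mathbb E[f_i\bar q]=0$. For any $A$, expanding $\sum_i\|\Pi_2f_i-A(q_i-\bar q)\|_2^2\ge0$ gives
$$W_2(f)\ge2A\sum_iQ_i-2A^2\Big(\sum_in_i^2-\frac1k\sum_{i,j}\langle z_i/\zeta,z_j/\zeta\rangle^2\Big).$$
The Gram matrix of the $z_i$ has rank at most $k-1$. Cauchy–Schwarz for its eigenvalues yields
$$W_2(f)\ge2A\sum_iQ_i-2A^2\Big(\sum_in_i^2-\frac{(\sum_in_i)^2}{k(k-1)}\Big).\tag{7}$$
This last step is an equality for $f^*$. We now choose $A$ so that the first step is too.

The function $\Pi_2f_i^*$ is a centered quadratic form on the span of the $z_j^*$. It is invariant under permutations that fix $i$. Under those permutations, the span splits into the line through $z_i^*$ and a nontrivial irreducible representation. So $\Pi_2f_i^*$ is a linear combination of $q_i^*$ and $\bar q^*$, with coefficients that do not depend on $i$.

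Since $\sum_i\Pi_2f_i^*=0$, we get $\Pi_2f_i^*=A(q_i^*-\bar q^*)$ for some $A$. Pairing with $q_i^*$ gives $Q^*=(2+o(1))A$, so $A\sim s^2/(2k)$.

With this $A$, (7) is an equality for $f^*$. Subtracting this equality from (7) and expanding around $n_i=n^*$ proves the lemma. ∎

## 6 The Simplex is Least Stable

*Proof of Theorem 1.1.* It suffices to show that every minimizer $f$ has $m=0$. We proceed in five steps.

**1. Using minimality.** We have $\sum_d(-r)^d\Delta_d\le0$. By Lemma 4.2(b),
$$\Delta_1\ \ge\ \Delta_0/r+r\Delta_2-r^{1.9}\zeta m\ \ge\ -2r^{0.9}\zeta m .\tag{8}$$
Together with (3), this gives
$$m\le\zeta D .\tag{9}$$

**2. Choosing the scores.** Let
$$\nu_i=|v_i|^2=n_i+\tfrac1k,\qquad \sigma_i=\max(\sqrt{\nu_i},\tfrac14).$$
By Lemma 2.1, $\sigma_i\le2$. Add further unused orthonormal directions $\omega_1,\dots,\omega_k$. Put $w_i=v_i+\beta_i\omega_i$, where $\beta_i=\sqrt{\sigma_i^2-\nu_i}$. Define
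$$N_i=\langle w_i,x\rangle/\sigma_i,\qquad c_i=(1-\sigma_i)s,\qquad Y_i=\langle w_i,x\rangle+c_i=s+\sigma_i(N_i-s).$$
Since $\langle w_i,\omega\rangle=1/\sqrt k$, the covariance $R$ of $N$ satisfies the hypothesis of Proposition 3.4.

Write
$$S=\sum_i(\nu_i-1)=\Delta_1/\zeta^2,\qquad V=\sum_i(\sigma_i-1)^2 .$$
Checking the cases $\beta_i=0$ and $\sigma_i=\frac14$ separately gives $\beta_i\le|\sigma_i-1|$, $|\nu_i-1|\le3|\sigma_i-1|$, and
$$\tfrac89(\sigma_i-1)^2\le(\nu_i-1)-2(\sigma_i-1)\le(\sigma_i-1)^2 .$$
Consequently
$$\sum_i(\sigma_i-1)\le\tfrac12S-\tfrac49V,\qquad \Big|\sum_i(\sigma_i-1)\Big|\le|S|+V .\tag{10}$$
Also $|v_i-w_i/\sigma_i|\le2|\sigma_i-1|$. Since $D$ is a minimum over orthonormal frames,
$$D\le2\operatorname{dist}^2(R)+8V .\tag{11}$$

Take $\kappa=rA/\zeta\sim rs/2$ in the definition of $h$. We will bound
$$\mathcal I=\sum_i\mathbb E[f_i\,h(Y_i)]-\mathbb E\,h(x_{\max})$$
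from both sides.

**3. Lower bound on $\mathcal I$.** As $f$ ignores the added directions, $\mathbb E[f_i\langle w_i,x\rangle]=\zeta n_i$ and $\mathbb E[f_i\langle w_i,x\rangle^2]=Q_i+\sigma_i^2\mu_i$. Hence
$$\mathcal I=\zeta S+\sum_ic_i\mu_i-\kappa\sum_i(Q_i-Q^*)-\kappa\sum_i\big[(\sigma_i^2-1+c_i^2)\mu_i+2\zeta c_in_i\big].$$
We estimate the three sums using (10), Lemma 5.1, the bound $\mu_i\le1.1/k$, and $s/k=\zeta(1-1/k)$:
$$\sum_ic_i\mu_i\ \ge\ -\tfrac12\zeta S+0.44\,\zeta V-\zeta|S|/k-s\sqrt{V\Delta_0},$$
$$\kappa\sum_i(Q_i-Q^*)\ \le\ \frac{r\Delta_2}{2\zeta}+Crs^2\zeta\,(|S|+V),$$
$$\kappa\Big|\sum_i\big[(\sigma_i^2-1+c_i^2)\mu_i+2\zeta c_in_i\big]\Big|\ \le\ Crs^2\zeta\,(|S|+V)+C\sqrt{V\Delta_0}.$$
Moreover, $2s\sqrt{V\Delta_0}\le\Delta_0/(4r\zeta)+4rs^2\zeta V$. Since $rs^2=O(s^2/k)=o(1)$, we obtain
$$2\zeta\,\mathcal I\ \ge\ \Delta_1-r\Delta_2-\frac{\Delta_0}{2r}+0.8\,\zeta^2V-\frac{Cs^2}k|\Delta_1| .\tag{12}$$

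**4. Upper bound on $\mathcal I$.** To apply Proposition 3.4 we must replace $h$ by $\tilde h$. The error has to vanish quadratically at $f^*$, since even a tiny additive error would not yield an exact theorem.

Write $\tilde h-h=g_1+g_2$, where
$$g_1(y)=(h(T_1)-h(y))\mathbf 1_{y<T_1},\qquad g_2(y)=\kappa(y-T_2)_+^2 .$$
Both functions are convex and nonnegative, with $|g_l'(y)|\le1+|y|$. Let $\Omega_1=\{x_{\max}<T_1\}$ and $\Omega_2=\{x_{\max}>T_2\}$. Each has probability at most $\exp(-k^{0.1})$, and $g_l(x_{\max})$ vanishes outside $\Omega_l$. By nonnegativity and convexity,
$$\begin{aligned}\sum_i\mathbb E[f_ig_l(Y_i)]-\mathbb Eg_l(x_{\max})\ \ge\ &\mathbb E\Big[\mathbf 1_{\Omega_l}\Big(\sum_if_ig_l(x_i)-g_l(x_{\max})\Big)\Big]\\&+\sum_i\mathbb E\big[\mathbf 1_{\Omega_l}f_i^*\,g_l'(x_i)\,e_i\big]+\sum_i\mathbb E\big[\mathbf 1_{\Omega_l}\delta_i\,g_l'(x_i)\,e_i\big].\end{aligned}$$
Here $e_i=\langle v_i-b_i,x\rangle+c_i$. The remaining part $\beta_i\langle\omega_i,x\rangle$ of $Y_i-x_i$ averages to zero.

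*First term.* For $l=1$ it is nonnegative, because $g_1$ is nonincreasing. For $l=2$ we have $\Omega_2\subseteq\Omega$ and $g_2'(x_{\max})\le H^2$. So the term is at least $-r^{10}m$, by Lemma 4.2(a).

*Second term.* By symmetry, there are numbers $\pi_1,\pi_2,\pi_3$ independent of $i$ such that
$$\mathbb E[\mathbf 1_{\Omega_l}f_i^*g_l'(x_i)\,x]=\pi_1b_i+\pi_2\omega,\qquad \mathbb E[\mathbf 1_{\Omega_l}f_i^*g_l'(x_i)]=\pi_3 .$$
Since $\Omega_l$ is rare, $|\pi_1|,|\pi_3|\le k^{-10}$. Also $v_i-b_i\perp\omega$. By (3) and (10), the term is $O(k^{-8})(m+|S|+V)$.

*Third term.* The affine function $e_i$ equals $U_\tau g$ for some $g$ with $\|g\|_2\le C(|v_i-b_i|+s|\sigma_i-1|)$. For $l=1$, apply (6) with $T=0$ and $Z=\mathbf 1_{M_i<T_1}$. For $l=2$, apply it with $T=T_2$ and $Z=1$. After summing over $i$, the term is $O(k^{-8})(m+D+V)$.

Finally, $\sum_if_i\tilde h(Y_i)\le\tilde h(\max_iY_i)$ pointwise. Using (9), we conclude that
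$$\mathcal I\le\mathbb E\tilde h(\max_iY_i)-\mathbb E\tilde h(M)+k^{-7}(D+V+|S|).$$
Proposition 3.4 and (10) now give
$$2\zeta\,\mathcal I\ \le\ \frac{Cs}k|\Delta_1|+o(1)\,\zeta^2V-\frac{c\,\zeta^2}{s^2k^{1.8}}\operatorname{dist}^2(R)+k^{-7}D .\tag{13}$$

**5. Putting it together.** Combining (11), (12) and (13), we get
$$\Delta_1-r\Delta_2-\frac{\Delta_0}{2r}\ \le\ \frac{Cs^2}k|\Delta_1|-k^{-1.85}\zeta^2D .$$
Write the first term on the right as $\eta\Delta_1$, with $|\eta|\le Cs^2/k$, and move it to the left. By the first inequality in (8), Lemma 4.2(b) and (9),
$$(1-\eta)\Delta_1-r\Delta_2-\frac{\Delta_0}{2r}\ \ge\ -|\eta|\,r|\Delta_2|-2r^{1.9}\zeta m\ \ge\ -k^{-1.89}\zeta^2D .$$
Hence $k^{-1.85}D\le k^{-1.89}D$, so $D=0$. By (9), $m=0$, and $f=f^*$ almost everywhere. ∎

## 7 From Gaussian Space to Plurality & Max-$k$-Cut

We use the following known reductions. Each applies to a fixed pair $(k,\rho)$.

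**Theorem 7.1** ([KKMO07, IM12]). *Fix $k\ge2$ and $\rho\in[-\frac1{k-1},0)$. Suppose that $\mathrm{Stab}_\rho(f)\ge\Gamma_k(\rho)$ for all Gaussian partitions $f$ into $k$ parts, in every dimension. Then:*

*(a) The conclusion of Theorem 1.2 holds for $(k,\rho)$.*

*(b) Under the Unique Games Conjecture, for every $\varepsilon>0$ it is NP-hard to distinguish Max-$k$-Cut instances of value at least $(1-\frac1k)(1-\rho)-\varepsilon$ from those of value at most $1-\Gamma_k(\rho)+\varepsilon$.*

*Proof of Theorems 1.2 and 1.3.* Theorem 1.1 supplies the hypothesis of Theorem 7.1, so Theorem 1.2 follows from part (a).

For $\rho\in[0,1)$, the Hermite expansion gives $\Gamma_k(\rho)\le\frac1k+(1-\frac1k)\rho$. So the ratio defining $\alpha_k$ is at least $1$ on this range. The ratio tends to $1$ as $\rho\uparrow0$, so $\alpha_k$ is also the infimum over $\rho\in[-\frac1{k-1},0)$. Applying part (b) at a nearly minimizing $\rho$ proves Theorem 1.3. ∎

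## References

- [Bor85] C. Borell. Geometric bounds on the Ornstein–Uhlenbeck velocity process. *Z. Wahrsch. Verw. Gebiete*, 1985.
- [DMN17] A. De, E. Mossel, J. Neeman. Noise stability is computable and low dimensional. arXiv:1701.01483, 2017.
- [FJ97] A. Frieze, M. Jerrum. Improved approximation algorithms for MAX $k$-CUT and MAX BISECTION. *Algorithmica*, 1997.
- [GKR18] B. Ghazi, P. Kamath, P. Raghavendra. Dimension reduction for polynomials over Gaussian space and applications. *CCC*, 2018.
- [Hei14] S. Heilman. Euclidean partitions optimizing noise stability. *Electron. J. Probab.*, 2014.
- [Hei26a] S. Heilman. Sharp hardness for MAX-3-CUT and Quantum MAX-CUT. arXiv:2608.00333, 2026.
- [Hei26b] S. Heilman. On the Propeller Conjecture. arXiv:2610.32158, 2026.
- [HMN16] S. Heilman, E. Mossel, J. Neeman. Standard simplices and pluralities are not the most noise stable. *Israel J. Math.*, 2016.
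- [IM12] M. Isaksson, E. Mossel. Maximally stable Gaussian partitions with discrete applications. *Israel J. Math.*, 2012.
- [KKMO07] S. Khot, G. Kindler, E. Mossel, R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? *SIAM J. Comput.*, 2007.
- [KN09] S. Khot, A. Naor. Approximate kernel clustering. *Mathematika*, 2009.
- [Lu26] Z. Lu. Symmetry breaking and phase transitions in Gaussian noise stability. arXiv:2612.31389, 2026.
- [MN22] E. Milman, J. Neeman. The Gaussian double-bubble and multi-bubble conjectures. *Ann. of Math.*, 2022.
- [MNT26] E. Milman, S. Nakamura, H. Tsuji. The Gaussian conjugate Rogers–Shephard inequality. 2026.
- [MOO10] E. Mossel, R. O'Donnell, K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. *Ann. of Math.*, 2010.
- [Mul26a] A. Mulgund. Stochastic domination of Gaussian maxima: a resolution of the Weak Simplex Conjecture. arXiv:2607.14087, 2026.
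- [Mul26b] A. Mulgund. Stochastic domination of Gaussian maxima by the regular simplex. arXiv:2609.28452, 2026.
- [NT25] S. Nakamura, H. Tsuji. The Gaussian correlation inequality for centered convex sets and the case of equality. 2025.
- [O'D14] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [Roy14] T. Royen. A simple proof of the Gaussian correlation conjecture extended to multivariate gamma distributions. *Far East J. Theor. Stat.*, 2014.

## A Proofs of the Superadditivity and Block Lemmas

### A.1 Superadditivity

**Lemma A.1** (cf. [NT25, MNT26, Mul26a]). *Let $N=(N_B)_B$ be a nonsingular centered Gaussian vector. Let $F_B\ge0$ be bounded and log-concave, with $\mathbb EF_B(N_B)=1$ and $\mathbb E[N_BF_B(N_B)]=0$. Then $\mathcal Z(F):=\mathbb E\prod_BF_B(N_B)\ge1$.*

*Proof.* Let $N'$ be an independent copy of $N$. By rotation invariance,
$$\mathcal Z(F)^2=\mathbb E\prod_BF_B\Big(\frac{N_B+N'_B}{\sqrt2}\Big)F_B\Big(\frac{N_B-N'_B}{\sqrt2}\Big).$$
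For fixed $N$, the factor indexed by $B$ is an even log-concave function of $N'$. By the Gaussian correlation inequality [Roy14], the expectation of a product of such functions is at least the product of their expectations. Thus $\mathcal Z(F)^2\ge\mathcal Z(F^{(1)})$, where
$$F_B^{(1)}(x)=\mathbb E\,F_B\Big(\frac{x+N'_B}{\sqrt2}\Big)F_B\Big(\frac{x-N'_B}{\sqrt2}\Big).$$

Regard $F_B$ as a density with respect to the law of $N_B$. Then $F_B^{(1)}$ is the density of the sum of two independent samples divided by $\sqrt2$. It is bounded and centered, and it is log-concave by Prékopa's theorem. Iterating gives $\mathcal Z(F)\ge\mathcal Z(F^{(j)})^{2^{-j}}$.

By the local central limit theorem for bounded densities, each $F_B^{(j)}$ converges pointwise to a strictly positive function. Fatou's lemma gives $\liminf_j\mathcal Z(F^{(j)})>0$, so $\mathcal Z(F)\ge1$. ∎

*Proof of Lemma 3.2.* Since $a>0$, the supremum defining $\Lambda_{R_B}(a_B)$ is attained at a point $t_B$ with $\nabla L_{R_B}(t_B)=a_B$. Put
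$$F_B(x)=e^{a_B\cdot x}\,\mathbf 1\{x\le t_B+R_Ba_B\}.$$
This function is bounded and log-concave. We use the identities
$$\mathbb E[e^{a\cdot N}g(N)]=e^{a^{\mathsf T}Ra/2}\,\mathbb Eg(N+Ra),\qquad \mathbb E[N\mid N\le t]=-R\nabla L_R(t).$$
They show that $\mathbb E[N_BF_B(N_B)]=0$ and that $\ln\mathbb EF_B(N_B)=\frac12a_B^{\mathsf T}R_Ba_B+L_{R_B}(t_B)$.

Let $R_0$ be the block-diagonal part of $R$, and put $u=t+R_0a-Ra$. After normalization, Lemma A.1 says that
$$\tfrac12a^{\mathsf T}Ra+L_R(u)\ \ge\ \tfrac12a^{\mathsf T}R_0a+\sum_BL_{R_B}(t_B).$$
Therefore
$$\Lambda_R(a)\ge L_R(u)-a\cdot u-\tfrac12a^{\mathsf T}Ra\ge\sum_BL_{R_B}(t_B)-a\cdot t-\tfrac12a^{\mathsf T}R_0a=\sum_B\Lambda_{R_B}(a_B).\qquad∎$$

### A.2 Gain in a Block

*Proof of Lemma 3.3.* In the given range, $\varphi(t_i)\asymp\psi(t_i)\asymp s/k$. We use Plackett's identity: for $i\neq j$, the derivative of $\Pr[N\le t]$ with respect to the correlation $R_{ij}$ is $\partial_i\partial_j\Pr[N\le t]$, where $\partial_i=\partial/\partial t_i$.

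**Blocks with small entries.** Suppose that $E=R_B-I$ has entries at most $k^{-1/4}$ in absolute value. Its absolute row sums are then at most $k^{-1/20}$. For $\vartheta\in[0,1]$, let $P(\vartheta)$ be the orthant probability at $t_B$ for the covariance $R_\vartheta=I+\vartheta E$. Then $P=1-o(1)$, and
$$P'=\sum_{i<j}E_{ij}\,\partial_i\partial_jP,\qquad P''=\sum_{i<j}\sum_{i'<j'}E_{ij}E_{i'j'}\,\partial_i\partial_j\partial_{i'}\partial_{j'}P .$$

Consider one of these derivatives, and let $\mathcal J$ be the set of distinct indices in it. It equals the marginal density at $t_{\mathcal J}$, multiplied by the conditional expectation given $x_{\mathcal J}=t_{\mathcal J}$ of
$$\mathbf 1\{x_l\le t_l\text{ for }l\notin\mathcal J\}\cdot\big(\text{a polynomial in }(R_\vartheta^{-1}x)_i,\ i\in\mathcal J\big).$$
The polynomial has degree at most two and bounded coefficients. For $\partial_i^2\partial_j^2$ it is $(R_\vartheta^{-1}x)_i(R_\vartheta^{-1}x)_j-(R_\vartheta^{-1})_{ij}$.

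The marginal density is $(1+o(1))\prod_{i\in\mathcal J}\varphi(t_i)$. Under the conditioning, the other coordinates have means $o(1)$ and variances at most $1$. So the indicator equals $1$ with probability $1-o(1)$. By the row-sum bound, $(R_\vartheta^{-1}x)_i=t_i+o(1)$ in $L^4$ for $i\in\mathcal J$.

It follows that $\partial_i^2\partial_j^2P\ge cs^4/k^2$, and that every derivative under consideration is at most $k^{-|\mathcal J|+o(1)}$ in absolute value. Since $(\sum_{i<j}|E_{ij}|)^2\le k^{2/5}\sum_{i<j}E_{ij}^2$,
$$(\ln P)''\ \ge\ \big(cs^4k^{-2}-k^{-2.6+o(1)}\big)\sum_{i<j}E_{ij}^2\ \ge\ 2\gamma_B .$$
Also $(\ln P)'(0)=\sum_{i<j}E_{ij}\psi(t_i)\psi(t_j)$. Taylor's theorem gives the claim.

**A pair with a large entry.** Let $B=\{1,2\}$ and $\varrho=R_{12}$, with $|\varrho|>k^{-1/4}$. Plackett's identity gives
$$\frac{\Pr[N_B\le t_B]}{\Phi(t_1)\Phi(t_2)}=1+\psi(t_1)\psi(t_2)\int_0^\varrho e^{K(\vartheta)}\,d\vartheta,$$
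$$K(\vartheta)=\frac{\vartheta t_1t_2}{1+\vartheta}-\frac{\vartheta^2(t_1-t_2)^2}{2(1-\vartheta^2)}-\frac12\ln(1-\vartheta^2).$$
We have $K(\vartheta)\le s^2\vartheta/2$ on $(-1,0]$, and $K(\vartheta)\ge s^2\vartheta/2$ on $[0,\frac12]$. Hence
$$\int_0^\varrho e^{K(\vartheta)}\,d\vartheta\ \ge\ \varrho+\tfrac18s^2k^{-1/2}.$$
For $\varrho>\frac12$ this holds because the integral over $[0,\frac12]$ is already at least $s^2/16$.

Now apply $\ln(1+y)\ge y-y^2$ to $y=\psi(t_1)\psi(t_2)(\varrho+\frac18s^2k^{-1/2})$. Since $y^2\le k^{-4+o(1)}$, the result is at least $\varrho\,\psi(t_1)\psi(t_2)+k^{-2.5}$, as required. ∎

## B Proofs of the Bounds on Higher Levels

### B.1 Thin Layers

*Proof of Lemma 4.1.* We start in one dimension. For a function $0\le w(t)\le1$ and any $t_0\in\mathbb R$,
$$\int_{|t|\ge T}w\,e^{2\epsilon_0t^2}\varphi\,dt\ \le\ Ce^{-(1/4-3\epsilon_0)T^2}\Big(\int w\,|t-t_0|\,\varphi\,dt\Big)^{1/2}.\tag{14}$$
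Indeed, for any $\lambda>0$ the integrand on the left is at most
$$\lambda w|t-t_0|\varphi+e^{2\epsilon_0t^2}\varphi\,\mathbf 1\{|t-t_0|<e^{2\epsilon_0t^2}/\lambda\}.$$
Summing over unit intervals shows that the second term contributes at most $Ce^{-(1/2-5\epsilon_0)T^2}/\lambda$. Optimizing $\lambda$ proves (14).

Expand $g=\sum_dh_d(x_j)g_d$, where the $h_d$ are the orthonormal Hermite polynomials and the $g_d$ do not depend on $x_j$. Put $\Xi^2=\sum_d(U_\tau g_d)^2$. By Cauchy–Schwarz and Mehler's formula,
$$|U_\tau g|^2\le\Xi^2\sum_d\tau^{2d}h_d(x_j)^2\le2e^{\epsilon_0x_j^2}\,\Xi^2 .$$
By hypercontractivity, $\|\Xi\|_4^2\le\sum_d\|U_\tau g_d\|_4^2\le\|g\|_2^2$. Apply (14) in the variable $x_j$, with $w=|\delta_j|$ and $t_0=M_j$. Hölder's inequality in the other variables then gives (6).

For the last assertion, take $\|g\|_2=1$ and $T=(1-\epsilon_0)s$. We bound $\mathbb E|\delta_jU_\tau g|$ on three regions that cover the space.

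- On $\{x_j\ge T\}$, (6) gives at most $k^{-0.492}\sqrt{m_j}$.
- On $\{M_j<T+1\}$, (6) and (1) give at most $k^{-1}\sqrt{m_j}$.
- Elsewhere $|x_j-M_j|\ge1$, so $|\delta_j|$ has mass at most $\min(m_j,3/k)$. Hölder's inequality and hypercontractivity give at most $(3/k)^{1/2-1/p}\sqrt{m_j}$.

The sum is at most $k^{-0.49}\sqrt{m_j}$, and the claim follows by duality. ∎

### B.2 The Smoothed Simplex

For real $\rho\in(-1,1)$ we have $U_\rho f_i^*(x)=P_i(\beta x_1,\dots,\beta x_k)$, where $\beta=\rho/\sqrt{1-\rho^2}$ and
$$P_i(y)=\int\varphi(t-y_i)\prod_{l\ne i}\Phi(t-y_l)\,dt .$$

**Lemma B.1.** *For all $x$, all $i,j$, and all $d\ge1$,*
$$|\Pi_df_i^*(x)-\Pi_df_j^*(x)|\le\frac Ck\,(4Hs^2)^d\,|x_i-x_j| .\tag{15}$$
*If $x_i\ge x_j$, then*
$$r^{11}e^{-5r^2H^2}(x_i-x_j)\ \le\ U_{-r}f_j^*(x)-U_{-r}f_i^*(x)\ \le\ C(x_i-x_j).\tag{16}$$

*Proof.* The function $P_i$ is entire. Let $\eta=s^{-2}$. For complex $|y_l|\le\eta$,
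$$|\varphi(t-y_l)|\le2\varphi(t)e^{\eta|t|},\qquad |\Phi(t-y_l)-\Phi(t)|\le2\eta\,\varphi(t)e^{\eta|t|}.$$
So $|\Phi(t-y_l)|$ is at most $0.6$ for $t\le0$, at most $1-\bar\Phi(t)/2$ for $0\le t\le2s$, and at most $1+k^{-3}$ for $t\ge2s$. Integrating over these three ranges gives $|P_i(y)|\le C/k$ whenever $\|y\|_\infty\le\eta$.

The difference $P_i-P_j$ vanishes when $y_i=y_j$. By Cauchy's estimate, it is at most $C|y_i-y_j|/(k\eta)$ in absolute value when $\|y\|_\infty\le\eta/2$. Thus $\rho\mapsto U_\rho f_i^*(x)-U_\rho f_j^*(x)$ extends holomorphically to the disc $|\rho|\le\eta/(4H)$, where it is bounded by $C|x_i-x_j|/k$. Cauchy's estimate for its Taylor coefficients is (15).

The upper bound in (16) holds because the partial derivatives of $P_i$ are bounded on $\mathbb R^k$. For the lower bound, put $\beta=r/\sqrt{1-r^2}$ and $y_l=-\beta x_l$. Then
$$P_j(y)-P_i(y)=\int\big[\psi(t-y_j)-\psi(t-y_i)\big]\prod_l\Phi(t-y_l)\,dt,$$
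and the integrand is nonnegative. Restrict to $\beta H+2s\le t\le\beta H+2s+1$, where the product is at least $\frac12$. Since $-\psi'\ge\varphi$ on $[1,\infty)$, the integral is at least $\frac12\beta(x_i-x_j)\,\varphi(2\beta H+2s+1)$. This implies (16), because $e^{(2s+1)^2}\le r^{-9}$. ∎

### B.3 Proof of Lemma 4.2

**Part (a).** Put $\xi_l=U_{-r}\delta_l$. Suppose that $f_j(x)>0$ and $x_i=x_{\max}$. By Lemma 2.1(a),
$$U_{-r}f_j^*(x)-U_{-r}f_i^*(x)\le\xi_i(x)-\xi_j(x).$$
For $j\ne i$ we have $f_j(x)=\delta_j(x)$. So (16) gives, almost everywhere,
$$\mathcal L\le r^{-11}e^{5r^2H^2}\sum_{j,l}|\delta_j|\,|\xi_l| .$$
On $\Omega$ we have $H^2r^{-11}e^{5r^2H^2}\le r^{20}e^{\epsilon_0H^2}$. Also $e^{\epsilon_0H^2}\le e^{\epsilon_0x_j^2}Z_j$, where $Z_j=\exp(\epsilon_0\max(1,\max_{l\ne j}x_l^2))$ satisfies $\|Z_j\|_4^4\le Ck$.

Moreover, $\xi_l=U_\tau g$ with $g=U_{-r/\tau}\delta_l$, and $\|g\|_2\le\|U_\tau\delta_l\|_2\le\sqrt{m_l}$. Applying (6) with $T=0$ to each of the $k^2$ terms gives
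$$\mathbb E[\mathbf 1_\Omega H^2\mathcal L]\le Cr^{20}k^{9/4}m\le r^{10}m .$$

**Part (b).** If $i(x)$ denotes the maximizing index, then
$$\Delta_d=\sum_j\|\Pi_d\delta_j\|_2^2+2\,\mathbb E\sum_jf_j\,\big(\Pi_df_j^*-\Pi_df^*_{i(x)}\big).$$
By Lemma 4.1, the first sum is at most $2\tau^{-2d}k^{-0.98}m\le\tau^{-2d}r^{-0.03}\zeta m$.

We split the second term according to $\Omega$. Outside $\Omega$ we have $4Hs^2\le r^{-0.02}$. By (15), this region contributes at most $Cr^{-0.02d}\zeta m$ at level $d$.

On $\Omega$, (15) bounds the level-two integrand by $H^2\mathcal L$. To treat the higher levels there, write
$$\sum_{d\ge3}(-r)^d\Pi_d=U_{-r}-\Pi_0+r\Pi_1-r^2\Pi_2 .$$
By (15) and (16), the combined integrand is at most $CH^2\mathcal L$ in absolute value. By part (a), both contributions from $\Omega$ are $O(r^{10}m)$.

Adding these estimates gives
$$|\Delta_2|\le Cr^{-0.04}\zeta m,\qquad \Big|\sum_{d\ge3}(-r)^d\Delta_d\Big|\le Cr^{2.94}\zeta m,$$
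which imply (b) for large $k$. ∎
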